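\documentclass[a4paper,11pt]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{tikz-cd}
\usepackage{geometry}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{example}[theorem]{Example}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{introtheorem}{Theorem}

\newcommand{\caA}{\mathcal A}
\newcommand{\caB}{\mathcal B}
\newcommand{\caC}{\mathcal C}
\newcommand{\caD}{\mathcal D}
\newcommand{\caE}{\mathcal E}
\newcommand{\caF}{\mathcal F}
\newcommand{\caK}{\mathcal K}
\newcommand{\caM}{\mathcal M}
\newcommand{\caN}{\mathcal N}
\newcommand{\caQ}{\mathcal Q}
\newcommand{\caT}{\mathcal T}
\newcommand{\caV}{\mathcal V}
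\newcommand{\bZ}{\mathbb Z}
\newcommand{\Zt}{\mathbb Z_{(2)}}
\newcommand{\bR}{\mathbb R}
\newcommand{\bC}{\mathbb C}
\newcommand{\bF}{\mathbb F}
\newcommand{\bL}{\mathbb L}
\newcommand{\bS}{\mathbb S}
\newcommand{\Sp}{\mathsf{Sp}}
\newcommand{\Sh}{\mathsf{Sh}}
\newcommand{\D}{\mathsf D}
\newcommand{\Ind}{\mathsf{Ind}}
\newcommand{\Perf}{\mathsf{Perf}}
\newcommand{\Hyp}{\mathsf{Hyp}}
\newcommand{\Pn}{\mathsf{Pn}}
\newcommand{\Catdp}{\mathsf{Cat}^{\mathrm{dp}}}
\newcommand{\op}{\mathsf{op}}
\newcommand{\id}{\mathsf{id}}
\newcommand{\fib}{\mathsf{fib}}
\newcommand{\cofib}{\mathsf{cofib}}
\newcommand{\cont}{\mathrm{cont}}
\newcommand{\wC}{\widehat{\mathcal C}}
\DeclareMathOperator*{\colim}{colim}

\title[The Hilbert--Smith conjecture for cohomology manifolds]{Continuous $L$-theory and the Hilbert--Smith conjecture for cohomology manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

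\begin{document}

\begin{abstract}
We extend real $K$-theory and $L$-theory to dualizable $\infty$-categories with duality, and use this to prove that a locally compact group acting effectively on a connected cohomology manifold over $\bZ$, or just over $\Zt$, is a Lie group.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The Hilbert--Smith conjecture is the form of Hilbert's fifth problem that concerns transformation groups. It asserts that a locally compact group acting continuously and effectively on a connected manifold is a Lie group. It is classical in dimensions at most two \cite{MZ}, and Pardon \cite{Pardon} proved it in dimension three. In all dimensions it was proved for smooth \cite{BM}, Lipschitz \cite{RS} and quasiconformal \cite{Martin} actions.

The classical work on the general case, by Yang \cite{Yang} and Bredon--Raymond--Williams \cite{BRW}, takes place among generalized manifolds. A cohomology manifold in the sense of Borel \cite{Borel} has the local cohomology of $\bR^n$, but it need not contain any Euclidean open set. Examples are the ENR homology manifolds and the boundaries of hyperbolic Poincar\'e duality groups \cite{Bestvina}.

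We settle the conjecture for these spaces. Only their cohomology with coefficients in $\Zt$, the integers localized at $2$, plays a role.

\begin{introtheorem}[Theorem \ref{thm:HS}]\label{intro:HS}
Let $X$ be a connected cohomology manifold over $\Zt$, for example one over $\bZ$. Every locally compact Hausdorff group that acts continuously and effectively on $X$ is a Lie group. In particular, for no prime $p$ do the $p$-adic integers act effectively on $X$.
\end{introtheorem}

The space $X$ is not assumed to be metrizable, locally contractible, or of finite covering dimension.

To the best of our recollection, the case of topological manifolds was announced by OpenAI in 2026 \cite{OAI}, with an argument based on Witt groups and signatures of sheaves. We have not been able to consult that work, and we use no result from it. We claim no priority for the manifold case, nor for the idea of attacking the conjecture through signatures of sheaves. On a manifold, the non-vanishing of the relevant signature can be read off in a chart. Theorem \ref{intro:HS} needs an argument without charts, and we obtain one from a hermitian version of Efimov's continuous $K$-theory \cite{Efimov} in which $2$ is not inverted.

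Our construction resembles the method by which Heine--Spitzweck--Verdugo \cite{HSV} compare the real $S$-construction with the hermitian $Q$-construction. They pass to pro-dualities, that is, to possibly degenerate forms, where constructions that are not self-dual make sense. They regard a pro-duality as a duality on a category glued to its opposite, and they recover non-degeneracy by recognizing a term of the real $S$-construction. Efimov's resolution of a dualizable category by a compactly generated one is not self-dual either. It does carry a pro-duality, and the outcome is similar:

\vspace{0.5em}
\begin{center}
\emph{Glued to its dual, the resolution becomes a relative real $S_2$-construction.}
\end{center}
\vspace{0.5em}

This gives the following result.

\begin{introtheorem}[Theorem \ref{thm:extension}]\label{intro:extension}
Every Karoubi-localizing invariant of Poincar\'e $\infty$-categories extends uniquely to a localizing invariant of dualizable Poincar\'e $\infty$-categories.
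\end{introtheorem}

Theorem \ref{intro:extension} applies to the non-connective real $K$-theory and to the $L$-theory of Calm\`es et al.\ \cite{CDH4}. Sheaves on a locally compact Hausdorff space form a dualizable Poincar\'e $\infty$-category. A suitably self-dual sheaf, which we call a Poincar\'e sheaf, defines a Poincar\'e functor out of it. Applying $L$-theory we obtain a signature.

\begin{introtheorem}[Theorems \ref{thm:signature} and \ref{thm:odd}]\label{intro:signature}
Every $n$-dimensional Poincar\'e sheaf $P$ on a locally compact Hausdorff space $Y$ determines a homomorphism
$$\sigma_P\colon H^n_c(Y;\Zt)\to\Zt.$$
It is compatible with open restriction and proper pushforward, and additive for arbitrary orthogonal sums. For the constant sheaf on a connected oriented cohomology $n$-manifold over $\Zt$ it is an isomorphism.
\end{introtheorem}

To deduce Theorem \ref{intro:HS} we push the constant sheaf forward to the orbit space of an abelian profinite group and split it according to the characters of the group. All summands have the same signature, and the signatures have a finite non-zero sum. So there are only finitely many characters.

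Several ingredients have earlier sources. The glued category is an Ind-completed pairing category of \cite[Section 7.3]{CDH1}, and it plays the role that the category of lattices plays for small categories in \cite{CDH4}. Our treatment of sheaves follows the case of $K$-theory \cite{Efimov}. Characteristic classes of self-dual sheaves go back to Cappell--Shaneson--Weinberger \cite{CSW}; see also Ranicki--Weiss \cite{RW}. The last assertion of Theorem \ref{intro:signature} is modelled on Quinn's theorem that the local index of an ENR homology manifold is $1$ modulo $8$ \cite{Quinn}. The invariant that we use to prove it is modelled on the geometric fixed points of real topological Hochschild homology \cite{DMPR}.

\section{Background}

We collect the definitions and results that we quote. From now on ``category'' means $\infty$-category. We write $\hom$ for mapping spectra and $f^R$ for the right adjoint of a functor $f$.

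\subsection{Input}

A functor $Q\colon\caC\to\Sp$ on a stable category is quadratic if it is reduced and $2$-excisive. It has a symmetric bilinear cross effect $B$, a natural map $Q(x)\to B(x,x)$, and an exact linear part $\Lambda$ defined by the cofibre sequence
\begin{equation}\label{eq:linear}
B(x,x)_{hC_2}\to Q(x)\to\Lambda(x).
\end{equation}

We write quadratic functors covariantly. Thus a \emph{small Poincar\'e category} is a pair $(\caK,Q)$ such that $(\caK^\op,Q)$ is Poincar\'e in the sense of \cite{CDH1}. This means that $B(x,y)\simeq\hom(Dx,y)$ for an equivalence $D\colon\caK^\op\to\caK$. In the language of \cite{HSV} this is a stable category with genuine duality. Without the condition on $B$ one has a genuine pro-duality.

\begin{example}\label{ex:ring}
For a commutative ring $A$, the category $\Perf(A)$ with $Q_A(x)=(x\otimes_Ax)^{hC_2}$ is the Poincar\'e category of symmetric forms over $A$. We write $F(A)$ for the value of a functor $F$ on it. The functor $Q_A$ takes values in the derived category $\D(A)$. We extend it to a functor $Q_A\colon\D(A)\to\D(A)$ that preserves filtered colimits.
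\end{example}

\subsection{Localizing invariants}

A functor from small Poincar\'e categories to a stable category is \emph{localizing} if it is Karoubi-localizing in the sense of \cite{CDH2}, that is, if it takes Poincar\'e--Karoubi sequences to fibre sequences. Such a functor is invariant under idempotent completion. We use additivity in the following form.

\begin{proposition}[{\cite[Section 3.2]{CDH2}}]\label{prop:lagrangian}
Let $(\caK,Q)$ be a small Poincar\'e category. Let $\caN\subset\caK$ be a Lagrangian: a full stable subcategory on which $Q$ vanishes, whose inclusion has a left adjoint, and which is its own orthogonal complement for $B$. Then $F(\caK,Q)\simeq F(\Hyp(\caN))$ for every localizing functor $F$.
\end{proposition}

If $\caN$ or $\caN^\op$ has countable coproducts, then $F(\Hyp(\caN))\simeq0$ by the Eilenberg swindle.

Let $\Pn$ denote the space of Poincar\'e objects. It is corepresented by finite spectra with the universal Poincar\'e structure, whose cross effect is the smash product and whose linear part is the inclusion into $\Sp$ \cite[Section 4.1]{CDH1}.

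\begin{theorem}[\cite{CDH4}]\label{thm:L}
Among the spectrum-valued localizing functors under $\bS[\Pn]$ that vanish on hyperbolic categories there is an initial one, denoted $\bL$. It has the following properties.
\begin{enumerate}
\item There is a natural equivalence $\bL(\caK,Q[-n])\simeq\Sigma^{-n}\bL(\caK,Q)$.
\item It preserves filtered colimits.
\item For a regular noetherian ring $A$, the spectrum $\bL(A)$ is the periodic symmetric $L$-spectrum of $A$.
\end{enumerate}
\end{theorem}

The universal property is the main theorem of \cite{CDH4}, and (1) holds for every bordism invariant additive functor \cite[Section 3.5]{CDH2}. The cofinality squares in the introduction of \cite{CDH4} identify the cofibre of $L\to\bL$ with $(\mathbb K/K)^{tC_2}$, where $\mathbb K$ is non-connective $K$-theory. This gives (3). It also gives (2), because $L$, $K$ and $\mathbb K$ preserve filtered colimits and $\mathbb K/K$ is coconnective.

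The signature gives $\pi_0\bL(\bR)\cong\bZ$, and the Euler characteristic gives $\pi_0\bL(\bF_2)\cong\bZ/2$; see \cite{CDH3}. The spectrum $\bL(\bZ)_{(2)}$ is a sum of Eilenberg--Mac Lane spectra \cite{TW}.

\begin{notation}\label{not:theta}
We fix a map of spectra $H\Zt\to\bL(\bZ)_{(2)}$ that sends $1$ to the form $\langle1\rangle$. By base change it gives compatible maps $\theta\colon H\Zt\to\bL(A)_{(2)}$ for all commutative rings $A$.
\end{notation}

\subsection{Dualizable categories}\label{sec:dualizable}

Our reference is \cite[Section 1]{Efimov}. A presentable stable category $\caC$ is dualizable if it is a retract, through colimit-preserving functors, of a compactly generated one. Its dual $\caC^\vee$ is the category of colimit-preserving functors $\caC\to\Sp$. A functor is \emph{strongly continuous} if it has a colimit-preserving right adjoint.

A dualizable category is generated by its $\omega_1$-compact objects. Put $\wC=\Ind(\caC^{\omega_1})$. The colimit functor $c\colon\wC\to\caC$ has a fully faithful left adjoint $j$.

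A strongly continuous functor $f\colon\caC\to\caC'$ induces $\hat f\colon\wC\to\wC'$ with $c\hat f\simeq fc$. The mate $c\hat f^R\to f^Rc$ is an equivalence. Indeed, both sides preserve colimits, and on an $\omega_1$-compact object $a$ of $\caC'$ the map presents $f^Ra$ as the colimit of the $\omega_1$-compact objects over it. Passing to left adjoints gives $\hat fj\simeq jf$.

\subsection{Sheaves and cohomology manifolds}

All spaces are locally compact Hausdorff. We write $\Sh(X;A)$ for the category of $\D(A)$-valued sheaves on $X$, without hypercompletion, and $N_X$ for the constant sheaf with value $N$. We use proper base change and the projection formula as in \cite{Volpe}.

Verdier duality \cite[Theorem 5.5.5.1]{HA} says that $E\mapsto(U\mapsto\Gamma_c(U;E))$ is an equivalence from sheaves of spectra to cosheaves of spectra. The category $\Sh(X;A)$ is dualizable, and by Verdier duality the pairing $\Gamma_c(X;E\otimes_AE')$ identifies it with its dual; see \cite[Section 6]{Efimov}.

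\begin{definition}\label{def:cm}
Let $A$ be a principal ideal domain. An \emph{orientation} of dimension $n$ on a space $V$ is a homomorphism $\int\colon H^n_c(V;A)\to A$ with the following properties.
\begin{enumerate}
\item It induces an isomorphism $H^n_c(U;A)\to A$ for every non-empty connected open set $U\subset V$.
\item Every open neighbourhood $U$ of a point of $V$ contains an open neighbourhood $U'$ such that $H^i_c(U';A)\to H^i_c(U;A)$ is zero for all $i\neq n$.
\end{enumerate}
A \emph{cohomology $n$-manifold over $A$} is a locally connected space of finite cohomological dimension over $A$ that is covered by open sets admitting such an orientation.
\end{definition}

The cohomology manifolds of \cite[Chapter I]{Borel} and \cite[Section V.16]{Bredon} have these properties. A cohomology manifold over $\bZ$ is one over $\Zt$.

Let $X$ be an oriented cohomology $n$-manifold over $\Zt$. Complexes over a principal ideal domain split, so the orientation lifts to a map $\Gamma_c(X;\Zt)\to\Zt[-n]$. Tensoring with $N\in\D(\Zt)$ gives a natural map $\int\colon\Gamma_c(X;N)\to N[-n]$. We need Poincar\'e duality with unbounded coefficients.

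\begin{lemma}\label{lem:PD}
For every open set $U\subset X$ and every $N\in\D(\Zt)$, multiplication followed by $\int$ gives an equivalence
$$\Gamma(U;N)\to\hom_{\Zt}(\Gamma_c(U;\Zt),N[-n]).$$
Moreover, $H^i_c(U;\Zt)=0$ for $i>n$.
\end{lemma}

\begin{proof}
Both sides are sheaves in $U$. Let $U$ run through the connected open neighbourhoods of a point. By Definition \ref{def:cm}, the fibres of $\Gamma_c(U;\Zt)\to\Zt[-n]$ form a system whose transition maps eventually vanish on cohomology. Over a principal ideal domain a composite of two such maps is null. So the map is an equivalence on stalks.

Its fibre $E$ therefore has vanishing homotopy sheaves. For every $k$, it then lies in the subcategory generated under colimits by the $k$-fold suspensions of the sheaves $\Zt$ on open subsets, extended by zero. If $d$ is the cohomological dimension of $X$, it follows that $\Gamma_c(U;E)$ is $(k-d)$-connective for all $k$ and $U$. Hence $E\simeq0$ by Verdier duality.

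For the last claim take for $N$ an injective module, and note that $\Gamma(U;N)$ is coconnective.
\end{proof}

\section{Setting the stage}

In this section we introduce dualizable Poincar\'e categories and their exact sequences. A dualizable category may have no non-zero compact objects, so we express non-degeneracy through the pairing $B$.

\subsection{Dualizable Poincar\'e categories}

\begin{definition}\label{def:dp}
A \emph{dualizable Poincar\'e category} is a dualizable category $\caC$ with a quadratic functor $Q\colon\caC\to\Sp$ that preserves filtered colimits, such that $x\mapsto B(x,-)$ is an equivalence $\caC\to\caC^\vee$.

A \emph{Poincar\'e functor} $(\caC,Q)\to(\caC',Q')$ is a strongly continuous functor $f$ with a transformation $\eta\colon Q\to Q'f$, such that
\begin{equation}\label{eq:poincare}
B(x,f^Ry)\to B'(fx,ff^Ry)\to B'(fx,y)
\end{equation}
is an equivalence for all $x\in\caC$ and $y\in\caC'$. It is an \emph{embedding} if $f$ is fully faithful and $\eta$ is an equivalence. We write $\Catdp$ for the resulting category.
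\end{definition}

The transformation $\eta$ has a mate $\varepsilon\colon Qf^R\to Q'$, and a Poincar\'e functor is determined by the pair $(f^R,\varepsilon)$. Our examples arise in this form.

\begin{lemma}\label{lem:criterion}
Let $\caC$ and $\caC'$ be dualizable Poincar\'e categories. Let $g\colon\caC'\to\caC$ preserve colimits, and let $\varepsilon\colon Qg\to Q'$ be a transformation. Define $f\colon\caC\to\caC'$ by $B'(fx,y)\simeq B(x,gy)$, and define $fg\to\id$ by
$$B'(fgy',y)\simeq B(gy',gy)\xrightarrow{\varepsilon}B'(y',y).$$
If this is the counit of an adjunction $f\dashv g$, then $f$ together with the mate of $\varepsilon$ is a Poincar\'e functor.
\end{lemma}

\begin{proof}
In terms of $\varepsilon$, the map \eqref{eq:poincare} is $B(x,gy)\to B(gfx,gy)\to B'(fx,y)$. This is $B'(-,y)$ applied to $fx\to fgfx\to fx$, which is the identity.
\end{proof}

\begin{remark}\label{rem:cg}
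Let $\caC=\Ind(\caK)$ with $\caK$ idempotent complete. Then $Q$ is determined by its restriction to $\caK$, and $\caC^\vee\simeq\Ind(\caK^\op)$. So $(\caC,Q)$ is Poincar\'e exactly when $(\caK,Q)$ is. For compact $x$, the map \eqref{eq:poincare} between two such categories is induced by the canonical map $D'fx\to fDx$. We may therefore identify idempotent complete small Poincar\'e categories with the full subcategory of $\Catdp$ spanned by the compactly generated categories.

A Poincar\'e functor between these is an embedding as soon as it induces equivalences on mapping spectra and on $Q$ for a set of compact generators. Indeed, it is then fully faithful and hence preserves $B$. So the fibre of $\eta$ preserves colimits, and it vanishes on the generators.
\end{remark}

\subsection{Exact sequences}

\begin{notation}
For an embedding $i\colon\caA\to\caB$, let $\caB/\caA\subset\caB$ be the kernel of $i^R$, equipped with the restriction of $Q$. Its inclusion has the left adjoint $p(y)=\cofib(ii^Ry\to y)$.
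\end{notation}

\begin{lemma}\label{lem:quotient}
Let $i\colon\caA\to\caB$ be an embedding.
\begin{enumerate}
\item The category $\caB/\caA$ is a dualizable Poincar\'e category, and $p$ is a Poincar\'e functor. If $\caB$ is compactly generated, then so is $\caB/\caA$.
\item Poincar\'e functors out of $\caB$ that vanish on $\caA$ factor uniquely through $p$.
\item If $\caB\to\caE$ is another embedding, then $\caB/\caA\to\caE/\caA$ is an embedding with quotient $\caE/\caB$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1): The subcategory $\caB/\caA$ is closed under colimits. So it is a retract of $\caB$, and $p$ is strongly continuous and takes compact generators to compact generators. By \eqref{eq:poincare} for $i$, it consists of the objects $z$ with $B(ix,z)\simeq0$ for all $x\in\caA$. The equivalence $\caB\simeq\caB^\vee$ thus identifies it with the functors that vanish on $\caA$, that is, with $(\caB/\caA)^\vee$. For $p$ the map \eqref{eq:poincare} is $B(y,z)\to B(py,z)$, which is an equivalence by the same orthogonality.

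(2): A Poincar\'e functor $f$ vanishes on $\caA$ exactly when $f^R$ lands in $\caB/\caA$. The pair $(f^R,\varepsilon)$ is then the same as such a pair for $\caB/\caA$. By (1), the conditions \eqref{eq:poincare} for the two pairs are equivalent.

(3): The category $\caB/\caA$ is the intersection of $\caB$ and $\caE/\caA$, with the restricted quadratic functor. The right adjoint of its inclusion into $\caE/\caA$ is the restriction of the right adjoint of $\caB\to\caE$, and so it has kernel $\caE/\caB$.
\end{proof}

\begin{definition}
An \emph{exact sequence} in $\Catdp$ is one of the form $\caA\to\caB\to\caB/\caA$. A functor from $\Catdp$ to a stable category is \emph{localizing} if it preserves the zero object and takes exact sequences to fibre sequences.
\end{definition}

The quadratic functor $Qp^R$ of the quotient is the left Kan extension of $Q$ along $p$. So the exact sequences with three compactly generated terms are the Poincar\'e--Karoubi sequences of \cite[Section 1.3]{CDH2}.

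\section{A relative real \texorpdfstring{$S_2$}{S2}-construction}

Our goal here is to embed every dualizable Poincar\'e category into a compactly generated one on which all localizing functors vanish. The category $\wC$ carries the quadratic functor $Qc$, which is degenerate. We therefore glue $\wC$ to its dual.

\begin{construction}\label{con:M}
Let $(\caC,Q)$ be a dualizable Poincar\'e category. Define $b\colon\wC\to\wC^\vee$ by $b(d)=B(cd,c-)$. Let $\caM(\caC)$ be the category of triples
$$m=(d,\xi,\alpha),\qquad d\in\wC,\quad\xi\in\wC^\vee,\quad\alpha\colon\xi\to b(d).$$
It is presentable and stable, its colimits are computed componentwise, and
\begin{equation}\label{eq:homM}
\hom(m,m')\simeq\hom(d,d')\times_{\hom(\xi,bd')}\hom(\xi,\xi').
\end{equation}
We equip it with the quadratic functor
$$Q_\caM(m)=Q(cd)\times_{B(cd,cd)}\xi(d).$$
This functor preserves filtered colimits, and its cross effect is
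\begin{equation}\label{eq:BM}
B_\caM(m,m')\simeq\xi(d')\times_{B(cd,cd')}\xi'(d).
\end{equation}

The construction is functorial. A Poincar\'e functor $f$ sends $m$ to $(\hat fd,\xi\hat f^R,\alpha')$. Here $\xi\hat f^R$ is the left Kan extension of $\xi$ along $\hat f$, and $\alpha'$ is adjoint to
$$\xi\to B(cd,c-)\to B'(c\hat fd,c\hat f-).$$
The map of quadratic functors is induced by $\eta$ and by the unit $\xi\to\xi\hat f^R\hat f$.
\end{construction}

\begin{remark}
With $\caC$ in place of $\wC$ the construction gives the arrow category of $\caC$. Up to a shift of the duality, this is the term $S_2(\caC)$ of the real $S$-construction. On compact objects, $\caM(\caC)$ is the pairing category of \cite[Section 7.3]{CDH1} for the pro-duality $(\caC^{\omega_1},Q)$. The point of the next proposition is part (3), which is not a statement about compact objects.
\end{remark}

\begin{proposition}\label{prop:M}
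Let $\caC$ be a dualizable Poincar\'e category.
\begin{enumerate}
\item The category $\caM(\caC)$ is a compactly generated Poincar\'e category, and every localizing functor of small Poincar\'e categories vanishes on it.
\item The functor $\caM$ takes Poincar\'e functors to Poincar\'e functors, and embeddings to embeddings.
\item There is a natural embedding $e\colon\caC\to\caM(\caC)$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1): View $a\in\caC^{\omega_1}$ as a compact object of $\wC$, and put
$$a^+=(a,0,0),\qquad a^-=(0,\hom(a,-),0).$$
By \eqref{eq:homM} and \eqref{eq:BM} we have, for $m=(d,\xi,\alpha)$,
\begin{equation}\label{eq:generators}
\begin{aligned}
\hom(a^+,m)&\simeq\hom(a,d)\simeq B_\caM(a^-,m),\\
\hom(a^-,m)&\simeq\fib(\alpha)(a)\simeq B_\caM(m,a^+).
\end{aligned}
\end{equation}
The middle terms preserve colimits in $m$ and are jointly conservative. So the objects $a^\pm$ are compact generators, and $B_\caM(x,-)$ is corepresented by a compact object $Dx$ for every compact $x$. Both lines of \eqref{eq:generators} are induced by the same element
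$$\id_a\in\hom(a,a)\simeq B_\caM(a^-,a^+).$$
Hence the double dual map is an equivalence on the generators, and so on all compact objects. This shows that $\caM(\caC)$ is Poincar\'e.

Let $\caN$ consist of the objects $(0,\xi,0)$ with $\xi$ compact. The functor $Q_\caM$ vanishes on $\caN$. The projection $m\mapsto\xi$ is left adjoint to the colimit-preserving functor $\xi\mapsto(0,\xi,0)$, so it preserves compact objects. By \eqref{eq:generators}, an object $m$ is orthogonal to $\caN$ exactly when $d\simeq0$. Thus $\caN$ is a Lagrangian in the category of compact objects. Since $\caN^\op\simeq\caC^{\omega_1}$ has countable coproducts, the vanishing follows from Proposition \ref{prop:lagrangian}.

(2): The functor $\caM(f)$ preserves colimits. It sends $a^\pm$ to $(fa)^\pm$ and $\id_a$ to $\id_{fa}$. So it preserves compact objects and their duals. The mapping spectra from $a^\pm$ to $a'^\pm$ are $\hom(a,a')$, $\hom(a',a)$, $\Omega B(a',a)$ and $0$. The values of $Q_\caM$ on $a^+$ and $a^-$ are $\fib(Q(a)\to B(a,a))$ and $0$. An embedding $f$ preserves all of these, so Remark \ref{rem:cg} applies.

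(3): Put $e(x)=(jx,B(x,c-),\id)$. By \eqref{eq:homM} this functor is fully faithful, and $Q_\caM(ex)\simeq Q(x)$.

Since $j\dashv c$, precomposition with $c$ is left adjoint to precomposition with $j$. Hence
$$\hom(B(x,c-),\xi)\simeq\hom(B(x,-),\xi j).$$
For $\xi=bd$ the right side is $\hom(x,cd)\simeq\hom(jx,d)$, because $\caC\simeq\caC^\vee$. So \eqref{eq:homM} becomes $\hom(ex,m)\simeq\hom(B(x,-),\xi j)$. The right adjoint of $e$ is therefore given by
$$B(e^Rm,-)\simeq\xi j,$$
and it preserves colimits. By \eqref{eq:BM} we have $B_\caM(ex,m)\simeq\xi(jx)$, and \eqref{eq:poincare} is the displayed equivalence evaluated at $x$. So $e$ is an embedding.

It remains to prove naturality. The image $\caM^0(\caC)$ of $e$ consists of the triples with $\alpha$ invertible and $d$ in the image of $j$. The functor $m\mapsto cd$, together with the projection $Q_\caM(m)\to Q(cd)$, is natural in $\caC$. It restricts to an equivalence $\caM^0(\caC)\to\caC$ inverse to $e$. So it is enough to see that $\caM(f)$ preserves $\caM^0$. We have $\hat fjx\simeq jfx$ by Section \ref{sec:dualizable}. For the object $ex$, the map $\alpha'$ is
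$$B(x,c\hat f^R-)\simeq B(x,f^Rc-)\to B'(fx,c-),$$
which is an equivalence by \eqref{eq:poincare} for $f$.
\end{proof}

\begin{notation}
We put $\caT(\caC)=\caM(\caC)/\caC$. By Lemma \ref{lem:quotient} this is a functor from $\Catdp$ to compactly generated Poincar\'e categories.
\end{notation}

We do not claim that $\caT$ preserves exact sequences, and the next proof does not need it.

\begin{theorem}\label{thm:extension}
Let $\caV$ be a stable category. Restriction is an equivalence from localizing functors $\Catdp\to\caV$ to $\caV$-valued localizing functors of small Poincar\'e categories. Its inverse sends $F$ to
$$F^\cont=\Omega\circ F\circ\caT.$$
\end{theorem}

\begin{proof}
We have a natural exact sequence $\caC\to\caM(\caC)\to\caT(\caC)$, and localizing functors vanish on its middle term. So $F^\cont$ agrees with $F$ on compactly generated categories, and every localizing functor on $\Catdp$ is obtained from its restriction by the stated formula. Both equivalences are natural. It remains to show that $F^\cont$ is localizing.

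First let $\caA\to\caE$ be an embedding with $\caE$ compactly generated. Consider the diagram
\[
\begin{tikzcd}
\caT(\caA)\ar[r]\ar[d]&\caM(\caE)/\caA\ar[r]\ar[d]&\caT(\caE)\ar[d]\\
0\ar[r]&\caM(\caE/\caA)\ar[r]&\caT(\caE/\caA)
\end{tikzcd}
\]
of compactly generated Poincar\'e categories. By Proposition \ref{prop:M}(2) and Lemma \ref{lem:quotient}(3), the upper left map is an embedding with quotient $\caM(\caE)/\caM(\caA)$. The functor $F$ vanishes on this quotient and on $\caM(\caE/\caA)$. So it inverts both horizontal maps of the left square. The horizontal maps of the right square are quotients by the same category $\caE/\caA$, which is compactly generated. Hence $F$ takes both squares to pullback squares. The outer rectangle shows that
$$F^\cont(\caA)\to F^\cont(\caE)\to F^\cont(\caE/\caA)$$
is a fibre sequence.

Now let $\caA\to\caB$ be any embedding, and put $\caE=\caM(\caB)$. Consider
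\[
\begin{tikzcd}
\caA\ar[r]\ar[d]&\caB\ar[r]\ar[d]&\caE\ar[d]\\
0\ar[r]&\caB/\caA\ar[r]&\caE/\caA.
\end{tikzcd}
\]
By the first case, $F^\cont$ takes the outer rectangle to a pullback square. It does the same to the right square, whose horizontal maps are embeddings into compactly generated categories with the same quotient $\caE/\caB$. So it takes the left square to a pullback square.
\end{proof}

\begin{example}
Applied to non-connective real $K$-theory, the theorem gives a functor from $\Catdp$ to genuine $C_2$-spectra. By uniqueness, its underlying spectrum is Efimov's continuous $K$-theory and its geometric fixed points are $\bL^\cont$.
\end{example}

\begin{proposition}\label{prop:unions}
Let $F$ be a spectrum-valued localizing functor that preserves filtered colimits. Let $\caB\in\Catdp$ be generated under colimits by a directed family of embedded subcategories $\caA_i$. Then $\colim_iF^\cont(\caA_i)\simeq F^\cont(\caB)$.
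\end{proposition}

\begin{proof}
Embed $\caB$ into $\caE=\caM(\caB)$. By Theorem \ref{thm:extension} it suffices to show that $\colim_iF(\caE/\caA_i)\simeq F(\caE/\caB)$.

View the projections $p_i$ and $p$ onto these quotients as endofunctors of $\caE$. The object $\colim_ip_ix$ lies in every $\caE/\caA_i$, hence in $\caE/\caB$, and the fibre of $x\to\colim_ip_ix$ lies in $\caB$. So $\colim_ip_i\simeq p$. For compact $x,y\in\caE$ we get
$$\colim_i\hom(p_ix,p_iy)\simeq\colim_i\hom(x,p_iy)\simeq\hom(px,py),\qquad\colim_iQ(p_ix)\simeq Q(px).$$
The images of the compact objects of $\caE$ are compact generators of each quotient. Filtered colimits of small Poincar\'e categories are computed objectwise on mapping spectra and on quadratic functors \cite[Section 6.1]{CDH1}. So by Remark \ref{rem:cg} the functor $\colim_i(\caE/\caA_i)^\omega\to(\caE/\caB)^\omega$ is an equivalence of Poincar\'e categories after idempotent completion.
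\end{proof}

\section{Comparison between cohomology and \texorpdfstring{$L$}{L}-theory of sheaves}

We now map the compactly supported cohomology of a space to the $L$-theory of its sheaves. We then use this map to define the signature of a Poincar\'e sheaf.

\subsection{The comparison map}

\begin{construction}
Let $A$ be a commutative ring and $E\in\Sh(X;A)$. Let $\caQ(E)$ be the sheafification of $U\mapsto Q_A(E(U))$, and put
$$Q_X(E)=\Gamma_c(X;\caQ(E)).$$
Let $T\in\D(A)$ be the object for which the linear part of $Q_A\colon\D(A)\to\Sp$ is $T\otimes_A-$. Sheafifying \eqref{eq:linear} gives a cofibre sequence of sheaves of spectra
\begin{equation}\label{eq:sheaflinear}
(E\otimes_AE)_{hC_2}\to\caQ(E)\to T_X\otimes_AE.
\end{equation}
It shows that $\caQ$ is quadratic, preserves filtered colimits, and commutes with pullback along continuous maps. The cross effect of $Q_X$ is $\Gamma_c(X;E\otimes_AE')$. So $(\Sh(X;A),Q_X)$ is a dualizable Poincar\'e category.
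\end{construction}

\begin{lemma}\label{lem:sheaves}
The following are Poincar\'e functors: pullback along a proper map, extension of scalars along a ring map, and extension by zero along an open inclusion. If $U\subset X$ is open with complement $Z$, then
$$\Sh(U;A)\to\Sh(X;A)\to\Sh(Z;A)$$
is exact.
\end{lemma}

\begin{proof}
The right adjoints are proper pushforward, restriction of scalars and open restriction, and all of them preserve colimits. In the first two cases $\eta$ is given by pullback of compactly supported sections and by base change of forms.

The functor $\caQ$ is reduced and commutes with restriction to $U$ and to $Z$. So it commutes with extension by zero from $U$ and from $Z$. Hence $Q_U$ and $Q_Z$ are the restrictions of $Q_X$ to the sheaves that vanish on $Z$ and on $U$, respectively. This defines $\eta$ in the third case and proves exactness. In all three cases \eqref{eq:poincare} is the projection formula.
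\end{proof}

\begin{proposition}\label{prop:kappa}
Let $F$ be a spectrum-valued localizing functor that preserves filtered colimits. There are maps
$$\kappa_X\colon\Gamma_c(X;F(A))\to F^\cont(\Sh(X;A))$$
that commute up to homotopy with the three kinds of functors in Lemma \ref{lem:sheaves}.
\end{proposition}

\begin{proof}
Let $K$ be a compact space. The categories $\Sh(U;A)$ for open $U\subset K$ form a poset of embedded subcategories of $\Sh(K;A)$. We claim that
$$U\mapsto F^\cont(\Sh(U;A))$$
is a cosheaf. It vanishes on the empty set, and it takes directed unions to colimits by Proposition \ref{prop:unions}. For open sets $U$ and $V$, the functor
$$\Sh(U;A)/\Sh(U\cap V;A)\to\Sh(U\cup V;A)/\Sh(V;A)$$
is an equivalence, since Lemma \ref{lem:sheaves} identifies both sides with $\Sh(U\setminus V;A)$. This gives the Mayer--Vietoris property and proves the claim.

By Verdier duality the cosheaf has the form $\Gamma_c(-;\caF_K)$ for a sheaf of spectra $\caF_K$. Pullback along $K\to*$ gives a map
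$$F(A)\to F^\cont(\Sh(K;A))=\Gamma(K;\caF_K),$$
that is, a map of sheaves $F(A)_K\to\caF_K$. Applying $\Gamma_c(U;-)$ we obtain maps
$$\kappa_{U\subset K}\colon\Gamma_c(U;F(A))\to F^\cont(\Sh(U;A)),$$
which are natural in $U$ and in $A$.

Let $q\colon K'\to K$ be a map of compact spaces. Then $q^*$ takes $\Sh(U;A)$ into $\Sh(q^{-1}U;A)$. This gives a map of cosheaves on $K$, and so a map $\caF_K\to q_*\caF_{K'}$. The two resulting maps $F(A)_K\to q_*\caF_{K'}$ agree, since both are adjoint to the map induced by $K'\to*$. Hence $q^*$ intertwines $\kappa_{U\subset K}$ and $\kappa_{q^{-1}U\subset K'}$.

Define $\kappa_X=\kappa_{X\subset X^+}$, where $X^+$ is the one-point compactification. A proper map extends to the compactifications, which gives compatibility with proper pullback. For an open set $U\subset X$, the collapse map $X^+\to U^+$ shows that $\kappa_U\simeq\kappa_{U\subset X^+}$. This gives compatibility with extension by zero.
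\end{proof}

\subsection{The signature of a Poincar\'e sheaf}

We now take $A=\bR$, so that $Q_\bR(N)\simeq(N\otimes N)_{hC_2}$. Let $P\in\Sh(Y;\bR)$, and let $\beta\colon H^n_c(Y;P\otimes P)\to\bR$ be a linear map that is invariant under exchange of the factors. Since $\bR$ is a field of characteristic zero, $\beta$ lifts to a $C_2$-equivariant map $\Gamma_c(Y;P\otimes P)\to\bR[-n]$, uniquely up to homotopy.

\begin{definition}\label{def:psheaf}
The pair $(P,\beta)$ is a \emph{Poincar\'e sheaf} of dimension $n$ if the induced map
$$\Gamma(U;P\otimes N)\to\hom_\bR(\Gamma_c(U;P),N[-n])$$
is an equivalence for every open set $U\subset Y$ and every $N\in\D(\bR)$.
\end{definition}

\begin{example}\label{ex:psheaf}
By Lemma \ref{lem:PD}, the pair $(\bR_X,\int)$ is a Poincar\'e sheaf on every oriented cohomology $n$-manifold $X$ over $\Zt$. Poincar\'e sheaves are closed under finite orthogonal sums and open restriction. By the projection formula they are also closed under pushforward along a proper map $q$, where the form is induced by $q_*P\otimes q_*P\to q_*(P\otimes P)$.
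\end{example}

\begin{construction}\label{con:sigma}
Let $(P,\beta)$ be a Poincar\'e sheaf of dimension $n$ on $Y$. We apply Lemma \ref{lem:criterion} to $g(N)=P\otimes N$ and to
$$\varepsilon\colon Q_Y(P\otimes N)\simeq\big(\Gamma_c(Y;P\otimes P)\otimes N\otimes N\big)_{hC_2}\xrightarrow{\ \beta\ }Q_\bR(N)[-n].$$
The functor $f$ of that lemma is $f_P(E)=\Gamma_c(Y;E\otimes P)[n]$. The adjunction can be checked on the generators of $\Sh(Y;\bR)$, the sheaves $\bR_U$ extended by zero, where it is Definition \ref{def:psheaf}. So we have a Poincar\'e functor
$$f_P\colon\Sh(Y;\bR)\to(\D(\bR),Q_\bR[-n]).$$
The \emph{signature} $\sigma_P$ is the composite
\begin{align*}
H^n_c(Y;\Zt)&\xrightarrow{\ \theta\ }\pi_{-n}\Gamma_c(Y;\bL(\bR)_{(2)})\xrightarrow{\ \kappa_Y\ }\pi_{-n}\bL^\cont(\Sh(Y;\bR))_{(2)}\\
&\xrightarrow{\ f_P\ }\pi_{-n}\bL(\Perf(\bR),Q_\bR[-n])_{(2)}\cong\pi_0\bL(\bR)_{(2)}\cong\Zt.
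\end{align*}
It depends only on the isometry class of $(P,\beta)$.
\end{construction}

\begin{theorem}\label{thm:signature}
Let $P$ be a Poincar\'e sheaf of dimension $n$ on $Y$.
\begin{enumerate}
\item For an open set $V\subset Y$, the signature of $P|_V$ is the composite of $\sigma_P$ with $H^n_c(V;\Zt)\to H^n_c(Y;\Zt)$.
\item For a proper map $q\colon Y\to Y'$ we have $\sigma_{q_*P}=\sigma_P\circ q^*$.
\item Suppose that $P=\bigoplus_{i\in I}P_i$, and that $\beta$ vanishes on $H^n_c(Y;P_i\otimes P_{i'})$ for $i\neq i'$. Then every $P_i$ is a Poincar\'e sheaf. For each $u\in H^n_c(Y;\Zt)$, only finitely many of the numbers $\sigma_{P_i}(u)$ are non-zero, and their sum is $\sigma_P(u)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Comparing the pairs $(g,\varepsilon)$ shows that $f_{P|_V}$ is extension by zero followed by $f_P$, and that $f_{q_*P}\simeq f_P\circ q^*$. So (1) and (2) follow from Proposition \ref{prop:kappa}.

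(3): Let $\caD=\prod_I\D(\bR)$, with the quadratic functor $(N_i)\mapsto\bigoplus_iQ_\bR(N_i)[-n]$. This is a compactly generated Poincar\'e category. Its compact objects are the finitely supported families of perfect complexes. By Theorem \ref{thm:L},
$$\pi_{-n}\bL(\caD)_{(2)}\cong\bigoplus_I\Zt.$$

Define $g\colon\caD\to\Sh(Y;\bR)$ by $g((N_i))=\bigoplus_iP_i\otimes N_i$. Define $\varepsilon$ by projecting $\Gamma_c(Y;-)$ of the tensor square onto the diagonal summands and applying $\beta$. The functor $f$ of Lemma \ref{lem:criterion} is $E\mapsto(\Gamma_c(Y;E\otimes P_i)[n])_i$, and the hypothesis of that lemma says that
$$\Gamma\Big(U;\bigoplus_iP_i\otimes N_i\Big)\to\prod_i\hom_\bR(\Gamma_c(U;P_i),N_i[-n])$$
is an equivalence for all $U$. For a constant family $N_i=N$ this is, by orthogonality, the map of Definition \ref{def:psheaf} for $P$. Every family is a retract of the constant family with value $\bigoplus_iN_i$. So $f\colon\Sh(Y;\bR)\to\caD$ is a Poincar\'e functor.

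The projections $\caD\to\D(\bR)$ and the direct sum functor $\caD\to\D(\bR)$ are Poincar\'e functors to $(\D(\bR),Q_\bR[-n])$. Their right adjoints are the inclusions of the factors and the diagonal. Their composites with $f$ are therefore given by the pairs $(g,\varepsilon)$ of $P_i$ and of $P$. In particular every $P_i$ is a Poincar\'e sheaf. On $\bigoplus_I\Zt$ these functors induce the projections and the sum, which proves the claim.
\end{proof}

\section{Comparison of signature and degree}

So far nothing prevents the signature from being zero. This section rules that out for cohomology manifolds.

\begin{theorem}\label{thm:odd}
Let $X$ be a connected oriented cohomology $n$-manifold over $\Zt$, and let $u\in H^n_c(X;\Zt)$ satisfy $\int u=1$. Then $\sigma_{\bR_X}(u)$ is a unit of $\Zt$.
\end{theorem}

For the proof we map $L$-theory to a simpler localizing functor.

\subsection{Wu numbers}

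\begin{construction}\label{con:W}
Let $(\caC,Q)$ be a dualizable Poincar\'e category. Its linear part $\Lambda$ preserves colimits. So $\Lambda\simeq B(t,-)$ for a unique object $t\in\caC$, and we put
$$W(\caC)=B(t,t).$$

Regard $\caC^\vee$ as a functor of $\caC$ through precomposition with right adjoints. Condition \eqref{eq:poincare} says that $\caC\simeq\caC^\vee$ is natural on $\Catdp$. The maps $\varepsilon\colon\Lambda f^R\to\Lambda'$ make $\Lambda$ a section of the associated cocartesian fibration. So $t$ is such a section too, with structure maps $ft\to t'$, and $W$ is a functor $\Catdp\to\Sp$.

Explicitly, let a Poincar\'e functor be given by $(g,\varepsilon)$, and let $\nu\colon t\to gt'$ be adjoint to $ft\to t'$. Write $\varepsilon_B$ and $\varepsilon_\Lambda$ for the maps that $\varepsilon$ induces on cross effects and on linear parts. Then
\begin{align}
\varepsilon_\Lambda&\simeq\varepsilon_B\circ B(\nu,\id)\colon B(t,gy)\to B'(t',y),\label{eq:nu}\\
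W(f)&\simeq\varepsilon_B\circ B(\nu,\nu)\colon B(t,t)\to B'(t',t').\label{eq:Wf}
\end{align}
\end{construction}

For $\D(\bF_2)$ the object $t$ is the module $T$ of \eqref{eq:sheaflinear}. Its underlying spectrum is $\bF_2^{tC_2}$, and $W(\bF_2)=T\otimes_{\bF_2}T$.

\begin{lemma}\label{lem:w}
The functor $W$ is localizing. There is a natural transformation $w\colon\bL^\cont\to W$ that sends $\langle1\rangle\in\pi_0\bL(\bF_2)$ to the non-zero element $1\otimes1\in\pi_0(T\otimes_{\bF_2}T)$.
\end{lemma}

\begin{proof}
Let $\caA\xrightarrow{i}\caB\xrightarrow{p}\caB/\caA$ be exact, and let $t$ be the object of $\caB$ defined above. The linear parts of $\caA$ and of $\caB/\caA$ are restrictions of $B(t,-)$. By \eqref{eq:poincare} they are represented by $t_1=ii^Rt$ and $t_2=pt$, viewed as objects of $\caB$. So $W$ of the sequence is the result of applying $x\mapsto B(x,x)$ to the cofibre sequence $t_1\to t\to t_2$. This is a cofibre sequence because $B(t_1,t_2)\simeq0$.

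Hyperbolic categories have trivial linear part, so $W$ vanishes on them. On the category that corepresents $\Pn$ we have $t=\bS$ and $W=\bS$. By the Yoneda lemma, $1\in\pi_0\bS$ gives a transformation $\bS[\Pn]\to W$. Theorems \ref{thm:L} and \ref{thm:extension} extend it to $w$.

The Poincar\'e functor that classifies $\langle1\rangle$ induces the unit $\bS\to\bF_2^{tC_2}$ on linear parts. Hence $w\langle1\rangle=1\otimes1$, which is non-zero by the K\"unneth formula.
\end{proof}

\subsection{Comparison}

Let $X$ be as in Theorem \ref{thm:odd}, and let $M$ be a spectrum that admits a $\Zt$-module structure. By Lemma \ref{lem:PD} the complex $\Gamma_c(X;\Zt)$ is $(-n)$-connective, and $\int$ identifies its lowest homotopy group with $\Zt$. This gives maps
$$h_i\colon\pi_iM\cong H^n_c(X;\pi_iM)\cong\pi_{i-n}\Gamma_c(X;\tau_{\geq i}M)\to\pi_{i-n}\Gamma_c(X;M).$$

\begin{remark}\label{rem:h}
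The maps $h_i$ do not depend on the module structure. They are natural for all maps of sheaves of spectra $M_X\to M'_X$, since truncation of sheaves is functorial. Here we use that $X$ is connected, so that the induced map of homotopy sheaves is a single homomorphism $\pi_iM\to\pi_iM'$. The map $\int\colon\Gamma_c(X;M)\to M[-n]$ may depend on the module structure, but $\int\circ h_i=\id$ for every such structure.
\end{remark}

\begin{proof}[Proof of Theorem \ref{thm:odd}]
Let $A$ be one of $\Zt$, $\bR$ and $\bF_2$. Put $g(N)=N_X$ for $N\in\D(A)$. Since $Q_A$ takes values in $A$-modules, we can define
$$\varepsilon\colon Q_X(N_X)\simeq\Gamma_c(X;Q_A(N))\xrightarrow{\ \int\ }Q_A(N)[-n].$$
By Lemmas \ref{lem:PD} and \ref{lem:criterion}, this pair gives a Poincar\'e functor
$$f_A\colon\Sh(X;A)\to(\D(A),Q_A[-n]).$$
For $A=\bR$ it is the functor of Construction \ref{con:sigma} for $(\bR_X,\int)$. Let
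$$z_A=f_A\kappa_X\theta(u)\in\pi_{-n}\bL(\Perf(A),Q_A[-n])_{(2)}\cong\pi_0\bL(A)_{(2)}.$$

The pairs $(g,\varepsilon)$ are compatible with restriction of scalars, because $\int$ is natural. So the functors $f_A$ commute with extension of scalars, and $z_{\Zt}$ maps to both $z_\bR$ and $z_{\bF_2}$. The signature of a real form has the parity of its Euler characteristic, and the Euler characteristic is preserved by base change. So the signature of $z_\bR$ is a unit of $\Zt$ exactly when $z_{\bF_2}\neq0$. It is therefore enough to show that $w(z_{\bF_2})\neq0$. From now on $A=\bF_2$, and all spectra $W(-)$ that occur are $2$-local.

By \eqref{eq:sheaflinear}, the object $t$ of $\Sh(U;\bF_2)$ is $T_U$ for every space $U$. So
$$W(\Sh(U;\bF_2))\simeq\Gamma_c(U;T\otimes T),$$
compatibly with extension by zero and with proper pullback. Thus $w$ gives a map from the sheaf $\caF_{X^+}$ of Proposition \ref{prop:kappa} to the constant sheaf with value $T\otimes T$. By naturality of $w$ for the pullback along $X^+\to*$, its composite with $\bL(\bF_2)_{X^+}\to\caF_{X^+}$ is the constant map $w$. Hence $w\circ\kappa_X\simeq\Gamma_c(X;w)$. Since $u=h_0(1)$, Lemma \ref{lem:w} and Remark \ref{rem:h} give
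$$w\kappa_X\theta(u)=h_0(1\otimes1).$$

The object $t$ of $(\D(\bF_2),Q_{\bF_2}[-n])$ is again $T$. So the map $\nu$ attached to $f_{\bF_2}$ is an endomorphism of $T_X$. For $y=\bF_2$, both $\varepsilon_\Lambda$ and $\varepsilon_B$ in \eqref{eq:nu} are maps $\int\colon\Gamma_c(X;T)\to T[-n]$, but for two different module structures on $T$. The first uses that $Q_{\bF_2}$ takes values in modules, and the second uses that $T$ is an object of $\D(\bF_2)$. By Remark \ref{rem:h},
$$\pi_i(\nu)=\varepsilon_B\circ\nu\circ h_i=\varepsilon_\Lambda\circ h_i=\id$$
for every $i$. By the K\"unneth formula, $\nu\otimes\nu$ also induces the identity on homotopy sheaves. Now \eqref{eq:Wf} gives
$$w(z_{\bF_2})=\int(\nu\otimes\nu)\,h_0(1\otimes1)=\int h_0(1\otimes1)=1\otimes1\neq0.\qedhere$$
\end{proof}

\section{Comparison of characters}

We can now prove the main result.

\begin{theorem}\label{thm:HS}
Let $X$ be a connected cohomology manifold over $\Zt$. Every locally compact Hausdorff group that acts continuously and effectively on $X$ is a Lie group.
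\end{theorem}

We first treat abelian profinite groups acting on oriented cohomology manifolds.

\subsection{Character sheaves}

\begin{notation}
Let an abelian profinite group $G$ act continuously on a space $X$. The orbit space $Y=X/G$ is locally compact Hausdorff, and the quotient map $q\colon X\to Y$ is proper and open. Let $\widehat G$ be the group of continuous characters $G\to\bC^\times$. For $\chi\in\widehat G$, let $P_\chi$ be the sheaf on $Y$ whose sections over $V$ are the locally constant functions $\varphi\colon q^{-1}V\to\bC$ with $\varphi(gx)=\chi(g)\varphi(x)$. In particular $P_1=\bC_Y$.
\end{notation}

\begin{lemma}\label{lem:characters}
In this situation the following hold.
\begin{enumerate}
\item We have $q_*\bC_X\simeq\bigoplus_\chi P_\chi$. Hence $H^n_c(X;\bC)\cong\bigoplus_\chi H^n_c(Y;P_\chi)$, and $g^*$ acts on the summand of $\chi$ by $\chi(g)$.
\item Let $x\in X$, and let $\psi\in\widehat G$ be trivial on the stabilizer $G_x$. Then $P_\psi$ has a section of constant absolute value $1$ over a neighbourhood of $q(x)$.
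\end{enumerate}
\end{lemma}

\begin{proof}
The orbits are profinite spaces. By proper base change, $q_*\bC_X$ is concentrated in degree zero, and its stalk at $q(x)$ consists of the locally constant functions on $Gx$. A locally constant function on a compact invariant neighbourhood of $Gx$ is invariant under an open subgroup. Fourier decomposition for the finite quotient group now proves (1).

For (2), the function $gx\mapsto\psi(g)$ lies in the stalk of $P_\psi$ at $q(x)$. Represent it by a section $\varphi$. The set where $|\varphi|=1$ is open and invariant, and it contains $Gx$.
\end{proof}

\begin{proposition}\label{prop:local}
Let $X$ be a connected oriented cohomology $n$-manifold over $\Zt$. Let an abelian profinite group $G$ act continuously and effectively on $X$, and trivially on $H^n_c(X;\bC)$. Then $G$ is finite, and only the identity of $G$ fixes a non-empty open set pointwise.
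\end{proposition}

\begin{proof}
The map $\int$ on $H^n_c(X;\bC)$ is invariant. By Lemma \ref{lem:characters} it vanishes on $H^n_c(Y;P_\chi)$ for $\chi\neq1$. Since it is an isomorphism, $q^*$ identifies $H^n_c(Y;\bC)$ with $H^n_c(X;\bC)\cong\bC$. Compactly supported cohomology commutes with flat extension of coefficients. So $H^n_c(Y;\Zt)$ has rank one, and we can fix a class $u$ in it with $q^*u\neq0$.

Let $V\subset Y$ be open and non-empty. The map $\int$ is non-zero on $H^n_c(q^{-1}V;\bC)$, and it vanishes on the summands with $\chi\neq1$. So $H^n_c(V;\bC)\to H^n_c(Y;\bC)$ is surjective, and the cokernel of $H^n_c(V;\Zt)\to H^n_c(Y;\Zt)$ is a torsion group. Signatures take values in a torsion-free group. By Theorem \ref{thm:signature}(1) we conclude:
\begin{itemize}
\item[$(*)$] Two Poincar\'e sheaves of dimension $n$ on $Y$ that are isometric over some non-empty open set have the same signature.
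\end{itemize}

Regard $P=q_*\bC_X$ as a sheaf of real vector spaces. Equip it with the form obtained from the sheaf map $P\otimes_\bR P\to P$, $\varphi\otimes\varphi'\mapsto\varphi\overline{\varphi'}$, followed by the real part of $\int$. It is the orthogonal sum of two copies of $q_*\bR_X$, and so it is a Poincar\'e sheaf by Example \ref{ex:psheaf}. Theorems \ref{thm:signature} and \ref{thm:odd} give
$$\sigma_P(u)=2\,\sigma_{\bR_X}(q^*u)\neq0.$$
The sheaf map above takes $P_\chi\otimes_\bR P_{\chi'}$ into $P_{\chi/\chi'}$. So the decomposition $P=\bigoplus_\chi P_\chi$ is orthogonal. Put $s(\chi)=\sigma_{P_\chi}(u)$. By Theorem \ref{thm:signature}(3), the function $s$ on $\widehat G$ has finite support and non-zero sum.

Let $\psi$ be trivial on some stabilizer $G_x$. Multiplication by the section of Lemma \ref{lem:characters}(2) is an isometry $P_\chi\to P_{\chi\psi}$ over a neighbourhood of $q(x)$. By $(*)$ we get $s(\chi\psi)=s(\chi)$ for all $\chi$. Since the action is effective, the stabilizers have trivial intersection. By Pontryagin duality, the characters $\psi$ of this kind generate $\widehat G$. So $s$ is constant and non-zero. It has finite support, and therefore $\widehat G$ and $G$ are finite.

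Finally, suppose that $g\neq1$ fixes a non-empty open set $O$ pointwise. As $G$ is abelian, $g$ also fixes $GO$. Choose $\chi$ with $\chi(g)\neq1$. Then $P_\chi$ vanishes over $q(O)$, and $(*)$ gives $s(\chi)=0$. This is a contradiction.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{thm:HS}]
A locally compact Hausdorff group that is not a Lie group contains an infinite profinite subgroup \cite{DS}. Every infinite compact Hausdorff group contains an infinite abelian subgroup \cite{Zelmanov}, and we may take it to be closed. So it suffices to show that an abelian profinite group $G$ acting continuously and effectively on $X$ is finite. Let $n$ be the dimension of $X$.

We first find an open subgroup that fixes a non-empty open set. Choose an oriented open set $V\subset X$ and a point $x\in V$. By continuity, there are a connected open neighbourhood $U$ of $x$ and an open subgroup $H$ with $HU\subset V$ and $Hx\subset U$. Then $X'=HU$ is open, connected, oriented and $H$-invariant. By Lemma \ref{lem:characters}, the group $H$ acts on $H^n_c(X';\bC)\cong\bC$ through a continuous character. Let $H'$ be the kernel of that character, and let $N\subset H'$ be the subgroup that acts trivially on $X'$. By Proposition \ref{prop:local} the group $H'/N$ is finite. So $N$ is open in $G$.

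Let $O$ be the interior of the fixed set of $N$. It is non-empty, and we claim that it is closed. Let $y$ lie in its closure. Then $N$ fixes $y$. Choose an oriented open neighbourhood $V'$ of $y$. Since $N$ is compact, the set $\bigcap_{g\in N}gV'$ is open. Its component $U'$ containing $y$ is open, oriented and $N$-invariant. The set $U'\cap O$ contains a non-empty connected open set $U''$, and $H^n_c(U'';\bC)\to H^n_c(U';\bC)$ is an isomorphism. So $N$ acts trivially on $H^n_c(U';\bC)$. Apply Proposition \ref{prop:local} to the quotient of $N$ that acts effectively on $U'$. All of its elements fix $U''$, so it is trivial. Hence $U'\subset O$, which proves the claim.

Since $X$ is connected, $N$ acts trivially on $X$. The action is effective, so the open subgroup $N$ is trivial and $G$ is finite.
\end{proof}

\begin{remark}
The proof uses both the residue field and the fraction field of $\Zt$. The characters are separated in characteristic zero, and the non-vanishing of the signature is detected modulo $2$. We make no claim about spaces that are cohomology manifolds only over a field, or only over $\bZ_{(p)}$ for an odd prime $p$.
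\end{remark}

\begin{thebibliography}{DMPR21}

\bibitem[Bes96]{Bestvina}
M.~Bestvina, \emph{Local homology properties of boundaries of groups}, Michigan Math. J. 43 (1996).

\bibitem[BM46]{BM}
S.~Bochner and D.~Montgomery, \emph{Locally compact groups of differentiable transformations}, Ann. of Math. 47 (1946).

\bibitem[Bor60]{Borel}
A.~Borel, \emph{Seminar on transformation groups}, Annals of Mathematics Studies 46, Princeton, 1960.

\bibitem[Bre97]{Bredon}
G.~E. Bredon, \emph{Sheaf theory}, second edition, Springer, 1997.

\bibitem[BRW61]{BRW}
G.~E. Bredon, F.~Raymond and R.~F. Williams, \emph{$p$-adic groups of transformations}, Trans. Amer. Math. Soc. 99 (1961).

\bibitem[CDH-I]{CDH1}
B.~Calm\`es, E.~Dotto, Y.~Harpaz, F.~Hebestreit, M.~Land, K.~Moi, D.~Nardin, T.~Nikolaus and W.~Steimle, \emph{Hermitian K-theory for stable $\infty$-categories I: Foundations}, Selecta Math. 29 (2023), arXiv:2009.07223.

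\bibitem[CDH-II]{CDH2}
B.~Calm\`es et al., \emph{Hermitian K-theory for stable $\infty$-categories II: Cobordism categories and additivity}, arXiv:2009.07224.

\bibitem[CDH-III]{CDH3}
B.~Calm\`es et al., \emph{Hermitian K-theory for stable $\infty$-categories III: Grothendieck--Witt groups of rings}, Ann. of Math. 204 (2026), 119--220.

\bibitem[CDH-IV]{CDH4}
B.~Calm\`es et al., \emph{Hermitian K-theory for stable $\infty$-categories IV: Karoubi--Grothendieck--Witt theory}, arXiv:2611.13248.

\bibitem[CSW91]{CSW}
S.~Cappell, J.~Shaneson and S.~Weinberger, \emph{Classes topologiques caract\'eristiques pour les actions de groupes sur les espaces singuliers}, C. R. Acad. Sci. Paris 313 (1991).

\bibitem[DMPR21]{DMPR}
E.~Dotto, K.~Moi, I.~Patchkoria and S.~P. Reeh, \emph{Real topological Hochschild homology}, J. Eur. Math. Soc. 23 (2021).

\bibitem[DS18]{DS}
D.~Dikranjan and D.~Shakhmatov, \emph{Characterizing Lie groups by controlling their zero-dimensional subgroups}, Forum Math. 30 (2018).

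\bibitem[Efi24]{Efimov}
A.~I. Efimov, \emph{K-theory and localizing invariants of large categories}, arXiv:2405.12169.

\bibitem[HSV24]{HSV}
H.~Heine, M.~Spitzweck and P.~Verdugo, \emph{An equivalence between two frameworks for real algebraic $K$-theory}, arXiv:2410.07846.

\bibitem[Lur17]{HA}
J.~Lurie, \emph{Higher algebra}, 2017.

\bibitem[Mar99]{Martin}
G.~J. Martin, \emph{The Hilbert--Smith conjecture for quasiconformal actions}, Electron. Res. Announc. Amer. Math. Soc. 5 (1999).

\bibitem[MZ55]{MZ}
D.~Montgomery and L.~Zippin, \emph{Topological transformation groups}, Interscience, 1955.

\bibitem[Ope26]{OAI}
OpenAI, announcement of the Hilbert--Smith conjecture for topological manifolds, 2026. Cited from memory and not verified.

\bibitem[Par13]{Pardon}
J.~Pardon, \emph{The Hilbert--Smith conjecture for three-manifolds}, J. Amer. Math. Soc. 26 (2013).

\bibitem[Qui87]{Quinn}
F.~Quinn, \emph{An obstruction to the resolution of homology manifolds}, Michigan Math. J. 34 (1987).

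\bibitem[R\v S97]{RS}
D.~Repov\v s and E.~\v S\v cepin, \emph{A proof of the Hilbert--Smith conjecture for actions by Lipschitz maps}, Math. Ann. 308 (1997).

\bibitem[RW10]{RW}
A.~Ranicki and M.~Weiss, \emph{On the construction and topological invariance of the Pontryagin classes}, Geom. Dedicata 148 (2010).

\bibitem[TW79]{TW}
L.~Taylor and B.~Williams, \emph{Surgery spaces: formulae and structure}, Lecture Notes in Math. 741, Springer, 1979.

\bibitem[Vol21]{Volpe}
M.~Volpe, \emph{The six operations in topology}, arXiv:2110.10212.

\bibitem[Yan60]{Yang}
C.-T. Yang, \emph{$p$-adic transformation groups}, Michigan Math. J. 7 (1960).

\bibitem[Zel92]{Zelmanov}
E.~I. Zelmanov, \emph{On periodic compact groups}, Israel J. Math. 77 (1992).

\end{thebibliography}

\end{document}
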